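\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[The optimal H\"older exponent for parabolic equations]
{The optimal H\"older exponent for parabolic equations in non-divergence form and applications to Green's function estimates}
\author{Claude}
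\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the parabolic Krylov--Safonov estimates depend on the ellipticity ratio $K$. In every space dimension $d\ge2$, the best Harnack constant and the reciprocal of the best H\"older exponent are both
\[
\exp\bigl(K^{\frac{d^2}{d+1}+o(1)}\bigr)\quad\text{as }K\to\infty .
\]
The examples that show optimality have diagonal coefficients, smooth away from one point. As an application, we find the optimal $L^1$ H\"older exponent of the Green's function and the optimal rate of $L^1$ decay for parabolic equations in double divergence form, to the same precision.
\end{abstract}
\maketitle

\section{Introduction and main results}

We study the parabolic operator in non-divergence form and its formal adjoint in double divergence form,
\[
\cP u=u_t-\tr(\mathbf A D^2u),\qquad \cP^*v=-v_t-\dv^2(\mathbf Av),
\]
in $d\ge2$ space dimensions. The only assumption on the symmetric matrix $\mathbf A=\mathbf A(t,x)$ is
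\begin{equation}\label{ell}
K^{-1}\abs{\xi}^2\le \mathbf A\xi\cdot\xi\le\abs{\xi}^2,\qquad \xi\in\bR^d .
\end{equation}
Every uniformly parabolic operator with ellipticity ratio $K$ takes this form after time is rescaled. With time reversed, $\cP^*v=0$ is the Fokker--Planck--Kolmogorov equation of a diffusion without drift.

Much is known when $\mathbf A$ has Dini mean oscillation. In the elliptic case, Choi, Dong, Kim, and Kim \cite{CDKK} proved that solutions of the double divergence equation are differentiable at their zeros, and they deduced sharp bounds for the Green's function. Parabolic Green's function estimates under such a condition are in \cite{DKL}. These arguments freeze the coefficients, so their constants depend on a modulus of continuity. Without such a modulus, the theory of adjoint solutions and Green's functions \cite{Bau,FS,Esc} relies on the H\"older estimate and the Harnack inequality of Krylov and Safonov \cite{KS}.

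How much regularity does the Krylov--Safonov theorem provide? For equations in divergence form the corresponding question has been answered. The Harnack constant is $\exp(C\sqrt K)$ in the elliptic case \cite{BG}, and also in the parabolic case for a suitable unit of time \cite{Mos}. Guerra \cite{Gue} recently showed that the resulting H\"older exponent $\exp(-C\sqrt K)$ is optimal when $d\ge3$.

For $\cP$, solutions are Lipschitz in $x$ when $d=1$ \cite{Kru}. The H\"older exponent tends to zero as $K\to\infty$ for elliptic equations with $d\ge3$, by Safonov \cite{Saf}, and for parabolic equations with $d=2$, by Silvestre \cite{Sil}. In the other direction, Mooney \cite{Moo} proved that the elliptic exponent is at least $\exp(-CK^{d-1})$. The case of $K$ close to one is treated in \cite{KL}. We know of no earlier work that determines the rate for parabolic equations.

In this article we show that the rate is governed by the fractional power
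\[
\gamma:=\frac{d^2}{d+1}=d-1+\frac1{d+1}.
\]
We write $X=(t,x)$, $Q_r(X)=(t-r^2,t)\times B_r(x)$, $Q_r=Q_r(0)$, and
\[
Q^+=(-\tfrac14,0)\times B_{1/2},\qquad Q^-=(-\tfrac34,-\tfrac12)\times B_{1/2}.
\]
The letters $C$ and $c$ denote positive constants that depend only on $d$. Our first theorem is an a priori estimate. It uses no regularity of $\mathbf A$.

\begin{theorem}\label{thm1}
Let $d\ge2$ and $K\ge2$, and assume \eqref{ell}. Let $u$ be a bounded smooth solution of $\cP u=0$ in $Q_1$. Then
\begin{equation}\label{holder}
\osc_{Q_r}u\le 2r^{\alpha}\osc_{Q_1}u\quad\text{for }0<r\le1,\qquad \alpha=\exp(-CK^\gamma).
\end{equation}
If moreover $u\ge0$, then
\begin{equation}\label{harnack}
\sup_{Q^-}u\le\exp(CK^\gamma\log K)\,\inf_{Q^+}u .
\end{equation}
\end{theorem}

The main result is that the power $\gamma$ cannot be lowered in either estimate.

\begin{theorem}\label{thm2}
Let $d\ge2$. There are constants $C$ and $K_0$, depending only on $d$, with the following property. For $K\ge K_0$, put
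\[
N=K^\gamma\exp\bigl(-C\sqrt{\log K}\bigr).
\]
Then there are a diagonal matrix $\mathbf A$ satisfying \eqref{ell}, smooth in $\{t\le0\}\setminus\{0\}$, with $\mathbf A(16t,4x)=\mathbf A(t,x)$, and a smooth solution $0\le u\le1$ of $\cP u=0$ in $(-1,0)\times\bR^d$, such that
\[
\limsup_{r\to0}\,r^{-\alpha}\osc_{Q_r}u=\infty\quad\text{for }\alpha=e^{-N},
\qquad\text{and}\qquad
\sup_{Q^-}u\ge\tfrac12\ge e^{N}\inf_{Q^+}u .
\]
\end{theorem}

Let $\alpha(d,K)$ be the supremum of the exponents for which \eqref{holder} holds with some constant in place of $2$, where the constant may depend on $d$, $K$, and the exponent. Let $H(d,K)$ be the best constant in \eqref{harnack}. The two theorems give
\[
\lim_{K\to\infty}\frac{\log\log(1/\alpha(d,K))}{\log K}
=\lim_{K\to\infty}\frac{\log\log H(d,K)}{\log K}=\frac{d^2}{d+1}.
\]
In the plane, for example, $\alpha(2,K)=\exp(-K^{4/3+o(1)})$. Since $\gamma>d-1$, a comparison with \cite{Moo} shows that in every dimension the parabolic exponent is eventually smaller than any fixed power of the elliptic one. We do not remove the factors $\exp(C\sqrt{\log K})$ and $\log K$ that separate the two theorems.

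The proof of Theorem \ref{thm1} adapts Mooney's method of sliding paraboloids without localization \cite{Moo} to the parabolic contact sets of Krylov and Tso \cite{Kry,Tso}. The new point is the choice of the speed $\nu$ at which the paraboloids rise. At a contact point the relevant Jacobian is at most of order $(\nu K)^d$ if $D^2u\ge0$, and of order $K^{d-1}/\nu$ otherwise. The two bounds agree, and equal $K^\gamma$, when $\nu=K^{-1/(d+1)}$.

For Theorem \ref{thm2} we construct two interlocking regions, each of which traps the diffusion. Guerra's example \cite{Gue} also rests on two traps, which there are the wells of a potential. Ours are built on about $N$ scales, by adding fast oscillations to a pair of supersolutions. Such oscillations are the basic tool of convex integration \cite{MS}. See \cite{LST} for another recent counterexample for non-divergence equations. The difficulty here is that no exceptional set is allowed: at every point one of the two supersolutions must become large, while the ellipticity required by the other must stay bounded. We achieve this by letting each function give up a tiny amount of ellipticity at every step, in return for a larger gain on the thin set where the other one fails to grow.

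Theorem \ref{thm1} is proved in Section \ref{sec2}. Section \ref{sec3} describes a single step of the construction, and Section \ref{sec4} iterates it and completes the proof of Theorem \ref{thm2}. The application to Green's functions and to equations in double divergence form is Theorem \ref{thm3} in Section \ref{sec5}. Two auxiliary lemmas are proved in the Appendix.

\section{Proof of Theorem \ref{thm1}}\label{sec2}

Put $\widetilde Q=(-\frac78,-\frac38)\times B_{3/4}$. In the first two lemmas, $u\ge0$ is smooth and satisfies $\cP u\ge0$ in $Q_1$.

\begin{lemma}\label{barrier}
For $(s,y)\in\widetilde Q$ and $0<r\le\frac18$, we have $\inf_{B_r(y)}u(s,\cdot)\le r^{-CK}\inf_{Q^+}u$.
\end{lemma}

\begin{proof}
Fix $(t_1,x_1)\in Q^+$. Let $\bar x(t)$ be the affine path with $\bar x(s)=y$ and $\bar x(t_1)=x_1$, so that $\abs{\bar x'}\le10$. Set
\[
\tau=r^2+\frac{t-s}{64},\qquad z=\frac{\abs{x-\bar x(t)}^2}{\tau},\qquad
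\varphi=\tau^{-\beta}(e^{-\sigma z}-e^{-\sigma}).
\]
The region $\{s\le t\le t_1,\ z\le1\}$ lies in $Q_1$, and there
\[
\tau^{\beta+1}e^{\sigma z}\,\cP\varphi\le-\frac{\beta}{64}\bigl(1-e^{-\sigma(1-z)}\bigr)+C\sigma-\frac{4\sigma^2z}{K}.
\]
If $\sigma$ is a large multiple of $K$, the right side is negative for $z\ge\frac12$. If in addition $\beta$ is a large multiple of $\sigma$, it is negative for $z\le\frac12$ too. By comparison, $u\ge r^{2\beta}\varphi\inf_{B_r(y)}u(s,\cdot)$ in the region. Since $\varphi(t_1,x_1)\ge\frac12$, the lemma follows.
\end{proof}

\begin{lemma}\label{weak}
With $p=cK^{-\gamma}$, we have
\[
\sup_{h>0}\,h^{p}\,\abs{\{u>h\}\cap\widetilde Q}\le C\bigl(\inf_{Q^+}u\bigr)^{p}.
\]
\end{lemma}

\begin{proof}
We may assume that $u>0$ and $\inf_{Q^+}u=1$. Let $\bar u=u$ in $\widetilde Q$ and $\bar u=0$ elsewhere. This function is lower semicontinuous. Put $\nu=K^{-1/(d+1)}$. A paraboloid of opening $b$ with parameters $(y,a)$ is the function
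\[
\pi(t,x)=b\bigl(\nu t-\tfrac12\abs{x-y}^2+a\bigr).
\]
Let $\Gamma_b(t,x)$ be the maximum of $\pi(t,x)$ over the paraboloids of opening $b$ that lie below $\bar u$ in $(-\infty,t]\times\bR^d$. Then $0\le\Gamma_b\le\bar u$, the function $\Gamma_b+\frac b2\abs{x}^2$ is convex in $x$, and $\Gamma_b-b\nu t$ is nonincreasing in $t$. In particular, $\Gamma_b$ is Borel.

Let $E_b=\{X\in\widetilde Q:\Gamma_b(X)=u(X)\}$. Then $E_b\subset E_{2b}$. Also $u\le b$ on $E_b$, because a touching paraboloid is nonpositive outside $B_{3/4}$.

\smallskip\noindent\emph{New contact points.}
For $y\in\bR^d$ and $t\in\bR$, let
\[
a(y,t)=\min_x\Bigl\{\frac{\Gamma_b(t,x)}{2b}+\frac12\abs{x-y}^2\Bigr\}-\nu t .
\]
The function being minimized is uniformly convex. Its minimizer $x(y,t)$ is therefore Borel, and $y\mapsto x(y,t)$ is $2$-Lipschitz and onto. Moreover, $a(y,t)+\nu t/2$ is nonincreasing in $t$.

Suppose that $X=(t,x(y,t))\in\widetilde Q\setminus E_b$. Let $\pi$ be the paraboloid of opening $2b$ with parameters $(y,a(y,t))$. Up to time $t$ we have $\pi\le\Gamma_b$, with equality only at $X$. Thus $\pi<\bar u$ up to time $t$. Let $t'>t$ be the first time at which $\pi\ge\bar u$ at some point $X'=(t',x')$.

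For $s\ge t$, write $\pi(s,\cdot)=b(r(s)^2-\abs{\,\cdot-y}^2)$. Here $r(t)\ge\abs{x(y,t)-y}$ and $r(s)^2=r(t)^2+2\nu(s-t)$. For $t<s<\min(t',-\frac38)$, we have $B_{r(s)}(y)\subset B_{3/4}$ and $u(s,\cdot)\ge br(s)^2/2$ in $B_{r(s)/8}(y)$. Lemma \ref{barrier} then gives $r(s)\le Cb^{-1/(CK)}$. It follows that $X'\in\widetilde Q$ whenever $X$ belongs to
\[
F_b:=\{X\in\widetilde Q\setminus E_b:\ \dist(X,\partial\widetilde Q)>CKb^{-1/(CK)}\}.
\]
In that case $X'\in E_{2b}$.

We claim that $X'\notin E_b$. Otherwise a paraboloid $\pi'$ of opening $b$ lies below $\bar u$ up to time $t'$ and touches $u$ at $X'$. It has the same value and the same spatial gradient as $\pi$ at $X'$. Hence $\pi'>\pi$ at all earlier times. This contradicts $\pi'(X)\le\Gamma_b(X)=\pi(X)$.

\smallskip\noindent\emph{The measure estimate.}
Put $w=u/(2b)$. The parameters of $\pi$ are the image of $X'$ under the map
\[
\Psi=\bigl(x+Dw,\ w-\nu t+\tfrac12\abs{Dw}^2\bigr),\qquad
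\abs{\det\nabla\Psi}=\abs{(\nu-w_t)\det(I+D^2w)} .
\]
On $E_{2b}$ we have $D^2w\ge-I$ and $\tr(\mathbf AD^2w)\le w_t\le\nu$. If $D^2w\ge0$, then $w_t\ge0$ and $D^2w\le\nu KI$, so the Jacobian is at most $\nu(1+\nu K)^d$. Otherwise $w_t\ge-d$, $D^2w\le CKI$, and one eigenvalue is negative, so the Jacobian is at most $CK^{d-1}$. Both bounds are at most $C\nu K^\gamma$.

On the other hand, the set of $(y,t)$ with $(t,x(y,t))\in F_b$ has measure at least $2^{-d}\abs{F_b}$. For each $y$, the map $t\mapsto a(y,t)$ multiplies distances by at least $\nu/2$. Fubini's theorem and the area formula give
\[
2^{-d-1}\nu\abs{F_b}\le\abs{\Psi(E_{2b}\setminus E_b)}\le C\nu K^\gamma\abs{E_{2b}\setminus E_b}.
\]
Thus $m_k=\abs{\widetilde Q\setminus E_{2^k}}$ satisfies
\[
m_{k+1}\le(1-\theta)m_k+\theta\,CK\,2^{-k/(CK)},\qquad\theta=cK^{-\gamma}.
\]
Since $\gamma\ge\frac43$, we may decrease $c$ so that $2^{-1/(CK)}\le1-\theta/2$. We then have $CK2^{-k/(CK)}\le(1-\theta/2)^{k-k_0}$ for $k\ge k_0$, with an integer $k_0\le CK\log K$. By induction, $m_k\le C(1-\theta/2)^{k-k_0}$. As $\theta k_0\le C$ and $\{u>2^k\}\cap\widetilde Q\subset\widetilde Q\setminus E_{2^k}$, the lemma follows.
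\end{proof}

\begin{lemma}\label{locmax}
Let $\cP u=0$ in a neighborhood of $\overline{Q_\rho(X_0)}$, and let $0<p\le2$. Then
\[
u_+(X_0)^p\le CK^d(p\rho)^{-d-2}\sup_{h>0}h^p\,\abs{\{u>h\}\cap Q_\rho(X_0)}.
\]
\end{lemma}

\begin{proof}
We use the Krylov--Tso estimate \cite{Kry,Tso}: if $v\le0$ on the parabolic boundary of a cylinder $Q_r(Y)$, then
\[
\sup v\le Cr^{\frac d{d+1}}\bigl\lVert(\det\mathbf A)^{-\frac1{d+1}}(\cP v)_+\bigr\rVert_{L^{d+1}(\{v>0\})}.
\]
Assume that $u(X_0)>0$, and put $\varrho(X)=\rho-\max(\abs{x-x_0},\sqrt{t_0-t})$. Let $Y=(s,y)$ maximize $\varrho^{(d+2)/p}u$ over $\overline{Q_\rho(X_0)}$. With $r=cp\varrho(Y)$, we have $u\le2u(Y)$ in $Q_r(Y)$. Apply the estimate to
\[
v=\frac{u}{u(Y)}-\frac12-\frac32\,\frac{\abs{x-y}^2+s-t}{r^2}.
\]
Since $v(Y)=\frac12$ and $\cP v\le Cr^{-2}$, we get $\abs{\{u>u(Y)/2\}\cap Q_r(Y)}\ge cK^{-d}r^{d+2}$. The lemma follows from $\rho^{d+2}u(X_0)^p\le\varrho(Y)^{d+2}u(Y)^p$.
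\end{proof}

We now prove the theorem. One of the functions $u-\inf_{Q_1}u$ and $\sup_{Q_1}u-u$ is at least $\frac12\osc_{Q_1}u$ on half of $\widetilde Q$. Lemma \ref{weak} therefore gives $\osc_{Q_{1/2}}u\le(1-e^{-CK^\gamma})\osc_{Q_1}u$, and \eqref{holder} follows by iteration. If $u\ge0$ and $X_0\in Q^-$, then $Q_{1/4}(X_0)\subset\widetilde Q$. Lemmas \ref{locmax} and \ref{weak} with $p=cK^{-\gamma}$ give $u(X_0)\le K^{C/p}\inf_{Q^+}u$, which is \eqref{harnack}. \qed

\section{Proof of Theorem \ref{thm2}: A single step}\label{sec3}

From now on, $K$ is large in terms of $d$. We put
\[
n=d+1,\quad L=K^{1/n},\quad \omega=e^{-\sqrt{\log K}},\quad T=(\log K)^2,\quad
\varepsilon=K^{-2d},\quad R=\omega^{-2d-7}.
\]
We shall use freely that $CT^C\le\omega^{-1}$, $\omega^{-C}\le K$, and $K^C\le e^{cT}$ for any fixed $C$ and $c$.

\subsection{The ellipticity required by a supersolution}
Time is the coordinate with index $0$. Write
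\[
\cD_0=-\partial_t,\qquad \cD_j=D_{jj}\ \ (1\le j\le d),\qquad \cD u=(\cD_0u,\dots,\cD_du).
\]
For $\kappa\ge1$, let $\mathcal A_\kappa$ be the set of $a\in\bR^n$ with $a_0=1$ and $\kappa^{-d}\le a_j\le\kappa$ for $j\ge1$. The vectors in $\mathcal A_L$ correspond to diagonal operators with ellipticity ratio $K$. For $m\in\bR^n$, put $S^\pm=\sum_{j\ge1}(m_j)_\pm$ and
\[
F_\kappa(m)=\min_{a\in\mathcal A_\kappa}a\cdot m=m_0+\kappa^{-d}S^+-\kappa S^-.
\]
Let $\cC$ be the set of vectors with at least one negative entry. For $m\in\cC$, define
\[
\kappa=\kappa(m)=\min\{\kappa\ge1:F_\kappa(m)\le0\},\qquad Z=\abs{m_0}+\kappa^{-d}S^++\kappa S^-.
\]
Then $\kappa^{-d}\abs{m}\le Z\le n\kappa\abs{m}$. If $\kappa>1$, then $F_\kappa(m)=0$, and so $-\kappa\,\partial_\kappa F_\kappa(m)\ge Z/2$. Hence $\kappa(\cdot)$ is locally Lipschitz, and
\begin{equation}\label{lip}
\abs{m}\,\abs{\nabla\log\kappa(m)}\le C\kappa(m)^{n}.
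\end{equation}

We attach natural units $s_j=Z/a_j$ to the entries of $m$. Here $a_0=1$. For $j\ge1$, we take $a_j=\kappa^{-d}$ if $m_j\ge0$, $a_j=\kappa$ if $\kappa m_j\le-\varepsilon Z$, and we interpolate linearly in $m_j$ in between. Then $s_0=Z$, $Z/\kappa\le s_j\le\kappa^dZ$, and
\begin{equation}\label{units}
\abs{m_j}\le s_j,\qquad\sum_{j=0}^d\frac{m_j}{s_j}\le d\varepsilon,\qquad
\frac{m_{i_*}}{s_{i_*}}\le-\frac1{2n}\ \text{ for some }i_* .
\end{equation}
The last inequality holds because the negative terms of $F_\kappa(m)$ have total size at least $Z/2$. Since $a\in\mathcal A_\kappa$, we also have
\begin{equation}\label{Fbound}
F_\kappa(m')\le Z\sum_{j=0}^d\frac{m'_j}{s_j}\qquad\text{for all }m'\in\bR^n .
\end{equation}

\subsection{Periodic building blocks}
Let $\bT=\bR/\mathbb Z$ and $\norm{s}=\dist(s,\mathbb Z)$. A bar denotes the mean over the torus. The operators $\cD_j$ act on functions of $y=(y_0,\dots,y_d)\in\bT^n$, with $y_0$ as time. Define the widths and volumes
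\[
w_0=\omega,\qquad w_1=\dots=w_d=\omega^{d+1},\qquad\theta_i=\prod_{j\ne i}w_j .
\]
Thus $\theta_0=\omega^{d(d+1)}$ and $\theta_i=\omega^{d^2}$ for $i\ge1$.

Fix a smooth $g:\bR\to[0,1]$ with $g=0$ on $(-\infty,0]$, $g=1$ on $[1,\infty)$, and $g''\le0$ wherever $g\ge\frac1{4n}$. Set
\[
g_{1j}(s)=g(\norm{s}/w_j-1),\qquad g_{2j}(s)=g(3-\norm{s-\tfrac12}/w_j).
\]
The first function is a wide plateau, equal to $1$ for $\norm s\ge2w_j$. The second is a narrow plateau, equal to $1$ for $\norm{s-\frac12}\le2w_j$.

\smallskip\noindent\emph{One-dimensional oscillations.}
Put $b_j(s)=g(2-2\norm s/w_j)$ and $c_j(s)=g(4-\norm{s-\frac12}/w_j)$. Let $h_{1j}(y_j)$ and $h_{2j}(y_j)$ be the periodic functions that vanish at $0$ and solve
\[
\cD_jh_{1j}=\frac{b_j}{\bar b_j}-1,\qquad \cD_jh_{2j}=\frac{\bar c_j-c_j}{1-\bar c_j}.
\]
For $e=1,2$, they satisfy
\begin{equation}\label{hprop}
\begin{gathered}
\cD_jh_{ej}=-1\ \text{ on }\operatorname{supp}g_{ej},\qquad
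-1\le\cD_jh_{1j}\le C/w_j,\qquad -1\le\cD_jh_{2j}\le C\omega,\\
\abs{h_{ej}^{(k)}}\le Cw_j^{-k}\ \ (0\le k\le3),\qquad \abs{h_{ej}'}\le\tfrac12\ \ (j\ge1).
\end{gathered}
\end{equation}
The last bound holds because $h_{ej}''\ge-1$ and, by symmetry, $h_{ej}'$ vanishes at $0$ and $\frac12$.

\smallskip\noindent\emph{Amplifiers.}
The functions in the next lemma are exponentially large where two coordinates lie on a plateau.

\begin{lemma}\label{amp}
For $e=1,2$, there is a smooth function $\Phi_e>0$ on $\bT^n$ with the following properties, in which $g_j=g_{ej}(y_j)$ and $g_*=\max_jg_j$.
\begin{enumerate}[\rm(a)]
\item $c\Phi_e\le\exp\bigl\{T\bigl(\sum_jg_j-g_*-\tfrac12\bigr)\bigr\}\le C\Phi_e$.
\item $\abs{\cD_j\Phi_e}\le R\Phi_e$ for all $j$, and $\abs{\nabla^k\Phi_e}\le K\Phi_e$ for $k\le3$.
\item If $g_*\ge\frac1{2n}$, there is an index $i$ with $g_i\ge g_*-\frac1T$ and $\cD_i\Phi_e\le-\frac12\Phi_e$.
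\item $\cD_j\Phi_1\le-\frac12\Phi_1$ whenever $y_j\in\operatorname{supp}g_{2j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
See the Appendix.
\end{proof}

\noindent\emph{Exchange of ellipticity.}
Let
\[
\chi_i(y)=\prod_{j\ne i}\bigl(g_{2j}(y_j)+g_{2j}(y_j+\tfrac12)\bigr).
\]
Then $0\le\chi_i\le1$ and $\bar\chi_i\le C\theta_i$. The function $\chi_i$ is invariant under translation by $\mathbf h=(\frac12,\dots,\frac12)$, and it equals $1$ on the tube
\[
\mathcal T_i=\{y:\norm{y_j}<2w_j\text{ for all }j\ne i\}.
\]
The Fourier coefficients of its $j$th factor are bounded by $Cw_j(1+w_j\abs{k})^{-5}$. Hence $\sum\abs{\hat\chi_i(k)}\le C$ and $\sum\abs k^3\abs{\hat\chi_i(k)}\le K$. Define
\[
\Psi_i(y)=\sum_{k\ne0}\frac{\hat\chi_i(k)\,e^{2\pi\sqrt{-1}\,k\cdot y}}{2\pi\sqrt{-1}\,k_0/s_0+4\pi^2\sum_{j\ge1}k_j^2/s_j}.
\]
Uniformly in the units $s_j$, we have
\begin{equation}\label{Psi}
\sum_j\frac{\cD_j\Psi_i}{s_j}=\bar\chi_i-\chi_i,\qquad\abs{\cD_j\Psi_i}\le Cs_j .
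\end{equation}
We fix $\eta=\eta(d)\in(0,1/n)$ so small that $\eta\sum_i\abs{\cD_j\Psi_i}\le s_j/(16n)$.

\subsection{The profile}
Let $m\in\cC$ with $\kappa=\kappa(m)\le K$. The parameters of a step are $\xi_0,\dots,\xi_d\in[0,\eta]$ and $\sigma_1,\sigma_2\in[0,2]$. Let $\vartheta_j$ be $0$ if $m_j/s_j\le-\frac1{2n}$, be $1$ if $m_j/s_j\ge-\frac1{4n}$, and be linear in $m_j/s_j$ in between. Put
\[
B=2^{d+3}d,\qquad E(\sigma)=e^{-dT}\bigl(e^{dT(\sigma-1)_+}-1\bigr),\qquad
\Theta=\abs m\sum_{e=1}^2E(\sigma_e)\Phi_e ,
\]
and, writing $a\wedge b=\min(a,b)$,
\begin{equation}\label{profile}
\psi(y)=\sum_i\xi_i\Psi_i(y)+B\sum_js_j\Bigl\{(\sigma_1\wedge1)\,\vartheta_jh_{1j}(y_j)+(\sigma_2\wedge1)\,h_{2j}(y_j)\Bigr\}+\Theta(y).
\end{equation}
Note that $\psi=0$ when all the parameters vanish. We say that $y$ is \emph{good} if $\Theta(y)\ge e^{T/3}\abs m$.

\begin{lemma}\label{step}
Let $y\in\bT^n$, $m'=m+\cD\psi(y)$, and $W=\abs m+\Theta(y)$.
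\begin{enumerate}[\rm(i)]
\item $m'\in\cC$ and $K^{-C}W\le\abs{m'}\le K^CW$.
\item There is an index $i$ such that $\kappa(m')\le C\max(R,\ \kappa\,\theta_i^{-1/d^2})$. If $\sigma_1=2$ and $y$ is not good, then $y\in\mathcal T_i$ for this index.
\item If $y$ is good, then $\kappa(m')\le CR$. If $\sigma_2=2$ and $y+\mathbf h\in\bigcup_i\mathcal T_i$, then $y$ is good.
\item If $\sigma_1=0$ and $\kappa\ge R/\omega$, then
\[
\log\kappa(m')\le\log\kappa+C_1\Bigl(\varepsilon+\omega\sigma_2+\sum_i\xi_i\theta_i\Bigr)-c_1\sum_i\xi_i\chi_i(y),
\]
where $C_1\ge1$ and $c_1\in(0,\frac12)$ depend only on $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $\Phi_e$ \emph{active} at $y$ if $\sigma_e>1$ and $\max_jg_{ej}(y_j)\ge\frac1{2n}$. By Lemma \ref{amp}(a), an amplifier that is not active satisfies $E(\sigma_e)\Phi_e(y)\le Ce^{-T/(2n)}$. By part (b) of that lemma, its contribution to $m_j'/s_j$ is less than $\varepsilon$ in size. Let $\Theta^*$ be the sum of the active terms of $\Theta$, and write
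\[
m'=\hat m+\cD\Theta^*(y).
\]
The $\Psi_i$ contribute at most $\frac1{16n}$ to $\hat m_j/s_j$, and so does $h_{2j}$ by \eqref{hprop}. Together with \eqref{units} and \eqref{hprop}, this gives
\begin{equation}\label{upper}
\abs{\hat m_j}\le Cs_j/w_j,\qquad\text{and}\qquad\hat m_j\le2s_j\ \text{ if }\sigma_1=0 .
\end{equation}

We claim that there is an index $i$ such that
\begin{equation}\label{direction}
\hat m_i\le-\frac{s_i}{10n}\qquad\text{and}\qquad\cD_i\Theta^*\le-\frac12\Theta^*.
\end{equation}

\emph{Case 1: $\Phi_2$ is active.} Take $i$ from Lemma \ref{amp}(c) with $e=2$. Then $y_i\in\operatorname{supp}g_{2i}$, so part (d) applies to $\Phi_1$. Both $\cD_ih_{1i}$ and $\cD_ih_{2i}$ equal $-1$ at $y_i$, and hence $\hat m_i\le(2-B)s_i$.

\emph{Case 2: only $\Phi_1$ is active.} Take $i$ from Lemma \ref{amp}(c) with $e=1$, so that $\cD_ih_{1i}=-1$ at $y_i$. If $\vartheta_i=1$, then $\hat m_i\le(2-B)s_i$. Otherwise $m_i/s_i<-\frac1{4n}$, and $\hat m_i/s_i\le-\frac1{8n}+2\varepsilon$.

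\emph{Case 3: neither is active.} Take $i=i_*$ from \eqref{units}. Then $\vartheta_i=0$ and $\Theta^*=0$.

This proves \eqref{direction}. Assertion (i) follows from \eqref{upper} and \eqref{direction}.

For $\kappa'\ge1$, define $a'\in\mathcal A_{\kappa'}$ by $a'_j=(\kappa')^{-d}$ for $j\notin\{0,i\}$, and $a_i'=\kappa'$ if $i\ge1$. By \eqref{direction} and Lemma \ref{amp}(b),
\begin{equation}\label{ampneg}
a'\cdot\cD\Theta^*\le-\tfrac14\Theta^*\qquad\text{if }\kappa'\ge CR .
\end{equation}
By \eqref{upper} and \eqref{direction},
\[
\frac{a'\cdot\hat m}{Z}\le
\begin{cases}
-c\,\kappa'/\kappa+C\omega^{-1}+C(\kappa/\kappa')^d\omega^{-d-1}&\text{if }i\ge1,\\
-c+C(\kappa/\kappa')^d\omega^{-d-1}&\text{if }i=0 .
\end{cases}
\]
The right side is negative for $\kappa'\ge C\kappa\omega^{-1}$ in the first case, and for $\kappa'\ge C\kappa\omega^{-(d+1)/d}$ in the second. In both cases the condition reads $\kappa'\ge C\kappa\theta_i^{-1/d^2}$. This proves the bound in (ii).

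Now let $\sigma_1=2$ and $y\notin\mathcal T_i$. Then $g_{1j}(y_j)=1$ for some $j\ne i$. So $\Phi_1$ is active, and $g_{1i}(y_i)\ge1-\frac1T$ in both Case 1 and Case 2. Lemma \ref{amp}(a) gives $\Phi_1(y)\ge ce^{T/2}$. Since $E(2)\ge\frac12$, the point $y$ is good. This completes (ii).

If $y$ is good, then $\Theta^*\ge\frac12e^{T/3}\abs m$ while $\abs{\hat m}\le K^C\abs m$. Hence \eqref{ampneg} gives $\kappa(m')\le CR$. If $y+\mathbf h$ lies in a tube, then $g_{2j}(y_j)=1$ for at least $d\ge2$ indices $j$, so $\Phi_2(y)\ge ce^{T/2}$. This proves (iii).

It remains to prove (iv), where Case 2 does not occur. In Case 1, take $\kappa'=\kappa/2$. Then
\[
a'\cdot\hat m\le\bigl(\tfrac12(2-B)+2+2^{d+1}d\bigr)Z\le0 .
\]
With \eqref{ampneg}, we get $\kappa(m')\le\kappa/2$. This suffices, since $c_1\sum\xi_i\chi_i\le\frac12$.

In Case 3, \eqref{units}, \eqref{Fbound}, \eqref{hprop}, and \eqref{Psi} give $F_\kappa(m')\le\beta Z$, where
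\[
\beta=C\Bigl(\varepsilon+\omega\sigma_2+\sum_i\xi_i\theta_i\Bigr)-\sum_i\xi_i\chi_i(y)\in[-1,C\omega].
\]
It is enough to show that $\log(\kappa(m')/\kappa)\le C\beta$ if $\beta\ge0$, and $\log(\kappa(m')/\kappa)\le c\beta$ if $\beta<0$. In the rest of the proof, $S^\pm$ refer to $m'$.

Suppose that $\beta\ge0$. We may assume that $F_\kappa(m')>0$. Then $\kappa^{-d}S^++\kappa S^-\ge cZ$ by \eqref{direction}: the second term is at least $cZ$ if $i\ge1$, and the first is if $i=0$. Hence $F_{\kappa e^s}(m')\le(\beta-cs)Z$ for $0\le s\le1$, and we take $s=C\beta$.

Suppose that $\beta<0$. By \eqref{upper}, we have $m_0'\le2Z$ and $\kappa^{-d}S^+\le2dZ$. So for $0\le s\le1$,
\[
F_{\kappa e^{-s}}(m')=e^{-s}F_\kappa(m')+(1-e^{-s})m_0'+(e^{ds}-e^{-s})\kappa^{-d}S^+\le(\beta/e+Cs)Z ,
\]
and we take $s=c\abs\beta$.
\end{proof}

\subsection{Adding the profile to a function}
Let $V\subset\bR^{n}$ be open and $\mu\ge1$. We call a smooth function $u$ \emph{$\mu$-regular} in $V$ if $\cD u\in\cC$ and
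\[
\mu^{-1}\abs{D\cD u}+\mu^{-2}\abs{\partial_t\cD u}\le\abs{\cD u}.
\]
We call a locally Lipschitz function $z$ \emph{$\mu$-slow} if $\mu^{-1}\abs{Dz}+\mu^{-2}\abs{z_t}\le1$.

\begin{lemma}\label{real}
There is a constant $C_2=C_2(d)$ with the following property. Let $u$ be $\mu$-regular in $V$, with $\kappa(\cD u)\le K$. Let the parameters $\xi_i$ and $\sigma_e$ be $\mu$-slow functions that vanish outside a compact subset of $V$ at distance at least $1/\mu$ from $\partial V$. Fix $y^o\in\bT^n$ and put $\lambda=K^{C_2}\mu$. Let $m'(X)$ be the vector of Lemma \ref{step} for $m=\cD u(X)$, the parameters at $X$, and $y=(\lambda^2t,\lambda x)+y^o$. Then there is a $K^C\mu$-regular function $\tilde u$ such that $\tilde u-u\in C_c^\infty(V)$ and
\[
\abs{\cD\tilde u}\ge\tfrac12\abs{m'},\qquad\abs{\log\kappa(\cD\tilde u)-\log\kappa(m')}\le\varepsilon\qquad\text{in }V .
\]
\end{lemma}

\begin{proof}
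By parabolic scaling, we may assume that $\mu=1$. Let $\psi(X,y)$ and $W(X,y)$ be formed with the data at $X$. By \eqref{lip}, the functions $\log\abs m$, $\log s_j$, and $\vartheta_j$ have gradients bounded by $K^C$. Also $\abs{E'}\le dT(E+e^{-dT})$ and $\Phi_e\le Ce^{dT}$. Hence \eqref{hprop}, Lemma \ref{amp}(b), and the series for $\Psi_i$ give
\[
\abs{\nabla_XW}+\abs{\nabla_y^k\psi}+\abs{\nabla_X\nabla_y^k\psi}\le K^CW,\qquad0\le k\le3 .
\]
Let $\tilde\psi$ be a mollification of $\psi$ in $X$ at the scale $\ell=\lambda^{-1/2}$. If $C_2$ is large, $W$ varies by at most a factor $2$ at this scale. So, for $j,k\le3$,
\[
\abs{\nabla_y^k(\tilde\psi-\psi)}\le K^C\ell W,\qquad
\abs{\nabla_X^j\nabla_y^k\tilde\psi}\le K^C\ell^{-(j-1)_+}W ,
\]
with $C$ independent of $C_2$. Put $\tilde u(X)=u(X)+\lambda^{-2}\tilde\psi(X,(\lambda^2t,\lambda x)+y^o)$. The chain rule and Lemma \ref{step}(i) yield
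\[
\abs{\cD\tilde u-m'}\le K^C\lambda^{-1/2}\abs{m'},\qquad\abs{\nabla\cD\tilde u}\le K^C\lambda^2\abs{m'}.
\]
Since $\kappa(m')\le K^2$, the lemma follows from \eqref{lip} once $C_2$ is large enough.
\end{proof}

\section{Proof of Theorem \ref{thm2}: The iteration}\label{sec4}

\subsection{Raising a pair of supersolutions}
Let $C_3=2nC_1/c_1$. With a constant $C_4=C_4(d)\ge2d+8$ to be fixed in the next proof, put
\[
J=\Bigl\lfloor\tfrac1n\sqrt{\log K}-C_4-11\Bigr\rfloor,\quad K_*=\omega^{-J-C_4},\quad
\delta=(C_3\omega^{d^2})^J,\quad k_*=\lfloor1/\delta\rfloor .
\]
Then
\begin{equation}\label{param}
\omega^{-10}K_*\le L/2,\qquad K^\gamma\omega^{C}\le k_*\le1/\delta\le K^\gamma .
\end{equation}

\begin{proposition}\label{iter}
Let $U\subset\bR^n$ be compact, and let $V$ be its $\frac1{100}$-neighborhood. Let $u^0$ and $u^1$ be $\mu$-regular in $V$, with $\kappa(\cD u^l)\le K_1$, where $K_*\le K_1\le L$. Then there are $K^{Ck_*}\mu$-regular functions $\tilde u^0$ and $\tilde u^1$ such that $\tilde u^l-u^l\in C_c^\infty(V)$,
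\[
\kappa(\cD\tilde u^l)\le\omega^{-5}K_1\quad\text{and}\quad\abs{\cD\tilde u^l}\ge K^{-Ck_*}\abs{\cD u^l}\quad\text{in }V,
\]
and
\[
\abs{\cD\tilde u^0}\,\abs{\cD\tilde u^1}\ge K^{-Ck_*}\exp\bigl(\tfrac13k_*(\log K)^{3/2}\bigr)\,\abs{\cD u^0}\,\abs{\cD u^1}\quad\text{on }U .
\]
\end{proposition}

\begin{proof}
For $0\le k\le k_*$ we construct $\mu_k$-regular functions $u_k^l$ and a $\mu_k$-slow function $z_k$ with values in $[0,1]$. The function $z_k$ records the ellipticity held in reserve. We start from $u_0^l=u^l$, $z_0=0$, and $\mu_0=\mu$. Write $\kappa_k^l=\kappa(\cD u_k^l)$ and $z_*=c_1\eta$. At step $k$, where $0\le k<k_*$, put
\[
\xi_i=\eta\wedge\frac{z_k+\delta}{2nC_1\theta_i},\qquad
\sigma_1^l=2\wedge\Bigl(4-\frac{2\kappa_k^l}{K_1}\Bigr)_+,\qquad
\sigma_2=2\wedge\frac{2z_k}{z_*},
\]
and
\[
\zeta_k=1\wedge\bigl(k_*-k-200\,k_*\dist(X,U)\bigr)_+ .
\]
These functions, and their products with $\zeta_k$, are $K^C\mu_k$-slow. We apply Lemma \ref{real} to $u_k^l$, with $K^C\mu_k$ in place of $\mu$, with the parameters $\zeta_k\xi_i$, $\zeta_k\sigma_1^l$, $\zeta_k\sigma_2$, and with $y^o=l\mathbf h$. The same $\lambda$ is used for $l=0$ and $l=1$. This defines $u_{k+1}^l$. We then set
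\[
y_k=(\lambda^2t,\lambda x),\qquad z_{k+1}=c_1\sum_i\xi_i\,\chi_i(y_k).
\]
The induction hypotheses hold with $\mu_{k+1}=K^C\mu_k$. The bound $\kappa_k^l\le K$, needed to continue, is verified next.

\smallskip\noindent\emph{Bound for the ellipticity.}
Fix $X$, and suppose that $\zeta_k(X)=1$. If $\kappa_k^l\le2K_1$, then $\kappa_{k+1}^l\le C\omega^{-2}K_1$ by Lemma \ref{step}(ii). If $\kappa_k^l>2K_1$, then $\sigma_1^l=0$ and Lemma \ref{step}(iv) applies. Since
\[
(C_1+1)\varepsilon\le\frac\delta2,\qquad C_1\omega\sigma_2\le\frac{z_k}2,\qquad C_1\sum_i\xi_i\theta_i\le\frac{z_k+\delta}2,
\]
and since $\chi_i$ is invariant under translation by $\mathbf h$, we obtain
\begin{equation}\label{budget}
\log\kappa_{k+1}^l+z_{k+1}\le\log\kappa_k^l+z_k+\delta .
\end{equation}
Because $k_*\delta\le1$, it follows that $\kappa_k^l\le C\omega^{-2}K_1$ as long as $\zeta_0,\dots,\zeta_{k-1}$ equal $1$ at $X$.

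At the first step with $\zeta_k(X)<1$, Lemma \ref{step}(ii) costs one more factor $C\omega^{-2}$. At all later steps $\zeta_k(X)=0$, so each of them costs at most a factor $e^\varepsilon$. Thus $\kappa_k^l\le\omega^{-5}K_1\le K$ for all $k$.

\smallskip\noindent\emph{Growth.}
By Lemma \ref{step}(i), we always have $\abs{\cD u_{k+1}^l}\ge K^{-C}\abs{\cD u_k^l}$. If $y_k+l\mathbf h$ is good for $u_k^l$, this improves by a factor $e^{T/3}$.

Fix $X\in U$, where $\zeta_k=1$ for every $k$. Call step $k$ a \emph{success} if $y_k+l\mathbf h$ is good for $u_k^l$ for at least one $l$. At step $0$ we have $\sigma_1^0=\sigma_1^1=2$. The points $y_0$ and $y_0+\mathbf h$ cannot both lie in tubes, because $2d>n$. So step $0$ is a success by Lemma \ref{step}(ii).

We claim that each success is followed by another within $J+1$ steps, unless the iteration ends first. Suppose that step $k$ is a success through the index $l$, and that the next $J+1$ steps are not successes. By Lemma \ref{step}(iii), $\kappa_{k+1}^l\le CR$.

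As long as $\kappa^l_{k+r}\le K_1$, we have $\sigma_1^l=2$ at step $k+r$. Lemma \ref{step}(ii) then gives an index $i=i_r$ with $y_{k+r}+l\mathbf h\in\mathcal T_{i}$, and so
\[
\kappa_{k+r+1}^l\le C\max\bigl(R,\ \kappa_{k+r}^l\theta_{i}^{-1/d^2}\bigr),\qquad
z_{k+r+1}\ge z_*\wedge\frac{z_{k+r}+\delta}{C_3\theta_{i}} .
\]
With $\Pi_r=(\theta_{i_1}\cdots\theta_{i_r})^{-1}$, it follows that
\begin{equation}\label{run}
\kappa_{k+r+1}^l\le C^{r+1}R\,\Pi_r^{1/d^2},\qquad z_{k+r+1}\ge z_*\wedge\bigl(\delta\,C_3^{-r}\,\Pi_r\bigr).
\end{equation}
We stop at the first $r$ for which $\Pi_r\ge\omega^{-d^2J}$. Then $r\le J$. Up to and including this index, the first bound in \eqref{run} is at most $C^{J+1}R\,\omega^{-J-2}$. Since $J+1\le\sqrt{\log K}$, this is at most $K_*$ if $C_4$ is large in terms of $d$. This fixes $C_4$, and it shows that the condition $\kappa^l\le K_1$ persists.

The second bound in \eqref{run} gives $z_{k+r+1}\ge z_*$. At step $k+r+1$ we therefore have $\sigma_1^l=\sigma_2=2$. Either $y_{k+r+1}+l\mathbf h$ is good for $u^l_{k+r+1}$, or it lies in a tube. In the second case, Lemma \ref{step}(iii) shows that $y_{k+r+1}+(1-l)\mathbf h$ is good for $u^{1-l}_{k+r+1}$. So this step is a success, a contradiction.

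Hence there are at least $k_*/(J+1)$ successes. Since $T/(J+1)\ge(\log K)^{3/2}$, the functions $\tilde u^l=u_{k_*}^l$ have the required properties.
\end{proof}

\subsection{A self-similar operator}
Put $\rho=(\abs x^2-t)^{1/2}$, $\mathsf d(t,x)=(16t,4x)$, $\mathcal H=\{t\le0\}\setminus\{0\}$, and
\[
U_1=\mathcal H\cap\{1\le\rho\le2\},\qquad U_2=\mathcal H\cap\{2\le\rho\le4\}.
\]
Let $V_1$ and $V_2$ be their $\frac1{100}$-neighborhoods. For each $i$, the sets $\mathsf d^kV_i$ with $k\in\mathbb Z$ are pairwise disjoint.

We have $\cD_0(-\log\rho)=-1/(2\rho^2)<0$. So in $V_1\cup V_2$ the function $-\log\rho$ is $C$-regular and has $\kappa\le C$.

Apply Proposition \ref{iter} on $U_1$, with $u^0=u^1=-\log\rho$ and $K_1=K_*$. Extend the two perturbations to $\mathsf d$-invariant functions. Apply the proposition again to the resulting pair, now on $U_2$ and with $K_1=\omega^{-5}K_*$, and extend in the same way. We obtain smooth functions
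\[
u^l=\phi^l-\log\rho,\qquad\phi^l\circ\mathsf d=\phi^l,\qquad l=0,1 .
\]
By \eqref{param}, $\kappa(\cD u^l)\le L/2$ in $\mathcal H$. In $V_1\cup V_2$ the functions $u^l$ are $\mu$-regular with $\mu=K^{Ck_*}$. On $U_1\cup U_2$,
\begin{equation}\label{big}
\max_l\abs{\cD u^l}\ge K^{-Ck_*}\exp\bigl(\tfrac16k_*(\log K)^{3/2}\bigr)\ge K^{10k_*}\mu^2 .
\end{equation}

We add constants so that $\min_{\mathcal H}\phi^l=0$, and we claim that
\begin{equation}\label{two}
\max(\phi^0,\phi^1)>M:=e^{k_*}\qquad\text{in }\mathcal H .
\end{equation}
It suffices to consider $X\in U_1\cup U_2$. Let $l$ attain the maximum in \eqref{big}, and put $m=\cD u^l(X)$. By \eqref{units}, some entry satisfies $m_i\le-K^{-2}\abs m$. Put $r=K^{-3}/\mu$. By regularity, $\cD_i\phi^l\le-K^{-3}\abs m$ in $\overline{Q_r(X)}\subset\mathcal H$. Recall that $\phi^l\ge0$. We integrate once backward in time if $i=0$, and twice along the $i$th axis if $i\ge1$. This gives $\phi^l(X)\ge\frac12r^2K^{-3}\abs m>M$, which proves \eqref{two}.

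By \eqref{two}, the relatively closed sets $\mathcal H_l=\mathcal H\cap\{\phi^l\le M\}$ are disjoint. They are also $\mathsf d$-invariant. Since $\kappa(\cD u^l)\le L/2$, we have $F_L(\cD u^l)<0$. So near each point of $\mathcal H_l$ some constant $a\in\mathcal A_L$ satisfies $a\cdot\cD u^l<0$. The set $\mathcal A_L$ is convex, and $\mathcal H/\mathsf d$ is compact. A partition of unity thus gives a smooth $\mathsf d$-invariant map $a:\mathcal H\to\mathcal A_L$ with $a\cdot\cD u^l\le0$ on $\mathcal H_l$ for $l=0,1$.

Finally, we replace $t$ by $t/L$ in all these functions, keeping their names, and we put $\mathbf A=L^{-1}\operatorname{diag}(a_1,\dots,a_d)$. Then $\mathbf A$ is $\mathsf d$-invariant and satisfies \eqref{ell}. Moreover, $\rho^2=\abs x^2-t/L$, and
\[
\cP u^l\ge0\qquad\text{on }\{\phi^l\le M\}.
\]

\subsection{The solution}
For $-1\le t<0$, put
\[
v^l=\Bigl(1-\frac{u^l+\abs x^2+2d(t+1)}{M}\Bigr)_+ .
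\]
Since $\log\rho\le\abs x^2$ there, we have $0\le v^l\le(1-\phi^l/M)_+$. Thus $v^0+v^1\le1$ by \eqref{two}, and $\cP v^l\le0$ in the bounded set $\{v^l>0\}$.

The matrix $\mathbf A$ has bounded derivatives in $[-1,t]\times\bR^d$ for each $t<0$. Let $u$ be the bounded solution of $\cP u=0$ in $(-1,0)\times\bR^d$ with $u(-1,\cdot)=v^0(-1,\cdot)$. Then $0\le u\le1$, and comparison in the sets $\{v^l>0\}$ gives
\[
v^0\le u\le1-v^1 .
\]
By Theorem \ref{thm1}, $u$ extends continuously to $t=0$.

Each $\phi^l$ vanishes at some point with $1\le\rho\le4$. The image of this point under $\mathsf d^{-k}$ lies in the closure of $Q_{K4^{-k}}$, and $u^l\le k\log4$ there. Therefore
\begin{equation}\label{plateau}
\inf_{Q_r}u+\inf_{Q_r}(1-u)\le\frac{C\log(K/r)}{M},\qquad0<r\le\tfrac12 .
\end{equation}
By \eqref{param} and $\gamma\ge\frac43$, we have $(\log M)/K\to\infty$ as $K\to\infty$. Lemma \ref{barrier}, applied to $1-u$ with $(s,y)=(-\frac58,0)$ and $r=\frac18$, now gives $\sup_{Q^-}u\ge\frac12$. Also $\inf_{Q^+}u\le\frac12M^{-1/4}$ by \eqref{plateau}.

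The bound \eqref{plateau} says that the oscillation of $u$ hardly decays over about $M$ scales. To pass to all scales, we use a classical resolvent estimate of Carleman type; see \cite{Ban}.

\begin{lemma}\label{carleman}
Let $S$ be a Hilbert--Schmidt operator on a separable complex Hilbert space, with spectral radius $r(S)$. If $b>0$ and $\abs z\ge r(S)+b$, then
\[
\norm{(z-S)^{-1}}\le\frac1b\exp\Bigl(\frac12+\frac{\norm S_{HS}^2}{2b^2}\Bigr).
\]
\end{lemma}

\begin{proof}
See the Appendix.
\end{proof}

Let $\alpha=M^{-1/4}$, and suppose that $\osc_{Q_r}u=O(r^\alpha)$ as $r\to0$. Put $v=u-u(0)$ and $Sf=f\circ\mathsf d^{-1}$. Let $\mathcal V$ be the complex linear span of $v,Sv,S^2v,\dots$, and regard $S$ as an operator on the closure of $\mathcal V$ in $L^2(Q_1)$.

Since $\mathbf A$ is $\mathsf d$-invariant, every $f\in\mathcal V$ solves $\cP f=0$ in $Q_1$. Lemma \ref{locmax} with $p=2$ gives
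\begin{equation}\label{L2}
\sup_{Q_{1/2}}\abs f\le K^C\norm f_{L^2(Q_1)} .
\end{equation}
Consequently $\sum_j\abs{e_j}^2\le K^C$ in $Q_{1/2}$ for every orthonormal family $e_j$ in $\mathcal V$. It follows that $\norm S_{HS}\le K^C$.

Let $z\ne0$ be in the spectrum of the compact operator $S$. Then $S^*f=\bar zf$ for some $f\ne0$, and so $\langle S^kv,f\rangle=z^k\langle v,f\rangle$. The functions $S^kv$ span a dense subspace, so $\langle v,f\rangle\ne0$. Since $\norm{S^kv}=O(4^{-k\alpha})$, we conclude that $r(S)\le4^{-\alpha}$.

Now apply Lemma \ref{carleman} on the circle $\abs z=2^{-\alpha}$, with $b=\alpha/4$. Cauchy's formula gives $\norm{S^k}\le2^{-k\alpha}\exp(K^C\alpha^{-2})$. For $k=\lfloor cM\rfloor$ with $c$ small, \eqref{plateau} and \eqref{L2} yield
\[
\frac14\le\sup_{Q_{1/2}}\abs{S^kv}\le\exp\bigl(-cM^{3/4}+K^CM^{1/2}\bigr).
\]
This is false for large $K$. Hence $\limsup_{r\to0}r^{-\alpha}\osc_{Q_r}u=\infty$.

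Both assertions of the theorem thus hold for every $N\le k_*/4$. In view of \eqref{param}, the proof is complete. \qed

\section{Applications to Green's function estimates}\label{sec5}

In this section $\mathbf A$ satisfies \eqref{ell} and is smooth in $\bR^{d+1}$, with bounded derivatives. Let $G(t,x;s,y)$ be the Green's function of $\cP$ in $\bR^{d+1}$. As a function of $(s,y)$, it solves $\cP^*G=0$ for $s<t$. We consider two estimates, for an exponent $\alpha\in(0,1]$. The first is
\begin{equation}\label{green}
\int_{\bR^d}\abs{G(t,x;s,y)-G(t,x';s,y)}\,dy\le C_0\Bigl(\frac{\abs{x-x'}}{\sqrt{t-s}}\Bigr)^\alpha .
\end{equation}
The second concerns the solution of
\[
v_t=\dv^2(\mathbf Av)\ \text{ for }t>0,\qquad v(0,\cdot)=v_0\in C_c^\infty(B_1),\qquad\int v_0=0,
\]
and reads
\begin{equation}\label{decay}
\norm{v(t,\cdot)}_{L^1(\bR^d)}\le C_0\,t^{-\alpha/2}\,\norm{v_0}_{L^1(\bR^d)} .
\end{equation}
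It measures how quickly the diffusion forgets its initial distribution. For the heat equation, both estimates hold with $\alpha=1$.

\begin{theorem}\label{thm3}
Let $d\ge2$ and $K\ge2$. The estimates \eqref{green} and \eqref{decay} hold for all such $\mathbf A$, with $C_0=4$ and $\alpha=\exp(-CK^\gamma)$. If $K\ge K_0$ and $N$ is as in Theorem \ref{thm2}, then neither estimate holds for all such $\mathbf A$ with $\alpha=e^{-N}$ and a constant $C_0$ depending only on $d$ and $K$.
\end{theorem}

\begin{proof}
If $\abs f\le1$, then $u(t,x)=\int G(t,x;s,y)f(y)\,dy$ solves $\cP u=0$ for $t>s$, and $\abs u\le1$. We apply \eqref{holder} in $Q_{\sqrt{t-s}}(t,x')$ and take the supremum over $f$. This gives \eqref{green}.

Let $\check G$ be the Green's function for the matrix $\mathbf A(-t,x)$. Then
\[
v(t,y)=\int\bigl(\check G(0,x;-t,y)-\check G(0,0;-t,y)\bigr)v_0(x)\,dx ,
\]
so \eqref{green} implies \eqref{decay}. Conversely, let $v_0$ approach a difference of two point masses. After translation and scaling, \eqref{decay} then implies \eqref{green}, with a larger constant.

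Suppose now that \eqref{green} holds uniformly with $\alpha=e^{-N}$, and let $\mathbf A$ and $u$ be as in Theorem \ref{thm2}. For each $t<0$, the restriction of $\mathbf A$ to $[-1,t]\times\bR^d$ has an extension of the kind considered here. Hence, for $-\frac12<t<0$ and $r>0$,
\[
\abs{u(t,x)-u(t,0)}\le C'\abs x^\alpha\le C'r^\alpha\bigl(1+\abs x^2/r^2\bigr),
\]
where $C'$ does not depend on $t$. Take $t=-r^2$ with $r$ small. For later times, compare $\pm(u-u(-r^2,0))$ with the supersolution $C'r^\alpha\{1+(\abs x^2+2d(t+r^2))/r^2\}$. This gives $\osc_{Q_r}u=O(r^\alpha)$, which contradicts Theorem \ref{thm2}.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{amp}}
We drop the index $e$, and we write $g_j$ and $h_j$ for $g_{ej}(y_j)$ and $h_{ej}(y_j)$. With $q=\omega^{-2}$, define
\[
\Phi=e^{-T/2}\exp\Bigl\{\sum_j(Tg_j+h_j)\Bigr\}\Bigl(\sum_je^{qTg_j}\Bigr)^{-1/q},\qquad
\pi_i=\frac{e^{qTg_i}}{\sum_je^{qTg_j}} .
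\]
Property (a) holds because the $h_j$ are bounded. The derivatives of $\log\Phi$ of order $k\in\{1,2,3\}$ are bounded by $C(qT\omega^{-d-1})^k$, which gives (b).

We have $\partial_i\log\Phi=T(1-\pi_i)g_i'+h_i'$ and $\partial_i\pi_i=qT\pi_i(1-\pi_i)g_i'$. Therefore
\begin{align*}
\cD_0\Phi/\Phi&=-T(1-\pi_0)g_0'+\cD_0h_0,\\
\cD_i\Phi/\Phi&\le T(1-\pi_i)g_i''+T^2(1-\pi_i)(2-q\pi_i)(g_i')^2+h_i''+2(h_i')^2,\qquad i\ge1 .
\end{align*}
On $\operatorname{supp}g_i$, \eqref{hprop} gives $\cD_0h_0=-1$ if $i=0$, and $h_i''+2(h_i')^2\le-\frac12$ if $i\ge1$. Since $g_{1j}\equiv1$ near $\operatorname{supp}g_{2j}$, this proves (d).

To prove (c), let $g_*\ge\frac1{2n}$. Suppose first that $q\pi_i\ge2$ for some $i\ge1$. Then $g_i\ge g_*-(\log q)/(qT)\ge g_*-1/T\ge\frac1{4n}$. So $g_i''\le0$, and the second formula gives $\cD_i\Phi\le-\Phi/2$. Otherwise $1-\pi_0\le2d/q$. Then $g_0=g_*$, and the first formula gives $\cD_0\Phi/\Phi\le CT\omega-1\le-\frac12$. \qed

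\subsection{Proof of Lemma \ref{carleman}}
Compressions of $S$ to finite-dimensional subspaces converge to $S$ in norm, and the spectral radius is upper semicontinuous. So it suffices to treat a matrix. In a suitable orthonormal basis, $S=\Delta+S'$, with $\Delta$ diagonal and $S'$ strictly upper triangular.

Put $Y=(z-\Delta)^{-1}S'$. Then $(z-S)^{-1}=(I-Y)^{-1}(z-\Delta)^{-1}$ and $\norm Y_{HS}\le\norm S_{HS}/b$. Let $\tau_1\le\tau_2\le\cdots$ be the singular values of $I-Y$. Since $Y$ is strictly triangular, $\prod\tau_j=1$ and $\sum(\tau_j^2-1)=\norm Y_{HS}^2$. Hence
\[
\tau_1^{-2}=\prod_{j\ge2}\tau_j^2\le\exp\sum_{j\ge2}(\tau_j^2-1)\le\exp\bigl(1+\norm Y_{HS}^2\bigr),
\]
which proves the lemma. \qed

\end{document}
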